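# Prime number races over a fixed finite field, without linear independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a sufficiently large finite field $\mathbb F_q$. We prove unconditionally that, for every irreducible modulus of large degree, almost every $r$-way prime number race is asymptotically fair: each ordering has density $1/r!+o(1)$. The main step is to show that the $L$-polynomial of every character of large order is irreducible over its cyclotomic field. We also show that the linear independence hypothesis, on which the earlier results rest, fails for every modulus of large degree.

## 1. Introduction

Let $q$ be a power of a prime $p$, and let $m\in\mathbb F_q[T]$ be monic of degree $M$. Let $\Pi(X;a)$ count the monic irreducibles $P\equiv a \pmod m$ of degree at most $X$. The Shanks–Rényi problem asks how often
$$\Pi(X;a_1)>\Pi(X;a_2)>\dots>\Pi(X;a_r).$$

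For a nonprincipal character $\chi$ modulo $m$, put $L^*(u,\chi)=\prod(1-\gamma u)$, where $\gamma$ runs over the inverse zeros of $L(u,\chi)$ of absolute value $\sqrt q$. Hypothesis LI concerns those arguments of the $\gamma$ that lie in $[0,\pi]$, taken with multiplicity over all $\chi$. It says that these arguments and $\pi$ are linearly independent over $\mathbb Q$.

**Previous results.** Over $\mathbb Z$, Rubinstein and Sarnak [RS] showed under GRH and LI that the density of each ordering tends to $1/r!$ as the modulus grows. Cha [Ca] proved the analogue for fixed $q$ and $M\to\infty$, and Sedrati [S] found the rate. Both assume LI. Martin and Ng [MN] work over $\mathbb Z$ under weaker, but unproved, independence hypotheses.

The general unconditional results take $q\to\infty$. Kowalski [K] and Bailleul, Devin, Keliher and Li [BDKL] treat one quadratic character to a generic modulus. Perret-Gentil [P] proves generic independence for logarithmically many characters in related families, but obtains the value $1/r!$ only under LI. Individual failures of LI, and families of ties, are known [Ca, S, BJLLS]. I know of no unconditional result giving the density $1/r!$, even asymptotically, for typical races between residue classes.

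**New results.** First, the conditional results for $M\to\infty$ are vacuous.

**Proposition 0.** *Let $q$ be odd and $M\ge3$. If $m$ satisfies LI, then $q$ is prime and $m\mid T^q-T$. In particular LI fails whenever $M>q$.*

Their main conclusion nevertheless holds for almost all races.

**Theorem A.** *There is an absolute constant $q_0$ with the following property. Fix $q\ge q_0$ and $r\ge2$. There is $c>0$ such that, for every irreducible $m$ of degree $M\ge 2$, all but $O(\varphi(m)^{r-c})$ tuples $(a_1,\dots,a_r)$ of invertible classes behave as follows. Each of the $r!$ orderings of the numbers $\Pi(X;a_i)$ holds on a set of $X$ whose lower and upper natural densities are*
$$\frac1{r!}+O\Big(\frac{\log M}{M}\Big).$$

So for large $M$, in almost every race, every ordering occurs with positive density and Chebyshev's bias dissipates.

Some tuples must be excluded. If $m(T+1)=m(T)$, then the classes $T$ and $T+1$ are tied forever. Irreducible $m$ of this kind exist in arbitrarily large degree, by Artin–Schreier theory.

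Theorem A rests on a result about individual $L$-functions.

**Theorem B.** *There are absolute constants $\eta>0$, $M_0$ and $q_0$ with the following property. Let $m$ be irreducible of degree $M\ge M_0$. Let $\chi$ be a character modulo $m$ of order at least $q^{(1-\eta)M}$, and let $\nu\le q^{(1+\eta)M}$ be a multiple of that order.*

1. *For every $q$, each irreducible factor of $L^*(u,\chi)$ over $\mathbb Q(\zeta_\nu)$ has degree at least $\eta M$.*
2. *If $q\ge q_0$, then $L^*(u,\chi)$ is irreducible over $\mathbb Q(\zeta_\nu)$, and no quotient of two distinct roots is a root of unity.*

The condition on the order excludes only $q^{(1-\eta+o(1))M}$ characters. For all the others, the central value is nonzero, and all zeros are simple if $q\ge q_0$. We also obtain linear independence for explicit single $L$-functions of unbounded degree.

**Corollary C.** *Let $q\ge q_0$ be an odd prime, and let $M$ be a prime that is large in terms of $q$. Let $m$ be irreducible of degree $M$, and let $\chi$ have order $q^M-1$. Then $\pi$ and the arguments of the $M-1$ inverse zeros of $L(u,\chi)$ are linearly independent over $\mathbb Q$.*

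I have not computed $q_0$. Theorem A does not cover small $q$ or composite $m$, and it does not identify the exceptional tuples.

**Method.** A cyclotomic integer with small conjugates is a short sum of roots of unity, a principle of Cassels and Loxton [L]. A factorization of $L$ therefore produces sparse integer-valued functions on $\mathbb F_q[T]/(m)$. The functional equation makes their additive Fourier transforms sparse too, so they nearly attain equality in the uncertainty principle. We show that this is incompatible with their multiplicative structure.

For Theorem A we use the observation, familiar from Serre's Frobenius tori, that $p$-adic valuations give directions in the group generated by Frobenius. By Theorem B and Stickelberger's theorem, these directions rotate the zeros of different $L$-functions almost independently.

## 2. Preliminaries

Write $\Delta(\chi)=\prod\gamma\in\mathbb Z[\chi]$ for the product of the inverse zeros of $L^*(u,\chi)$.

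*Proof of Proposition 0.* Suppose that $q$ is not prime or that $m\nmid T^q-T$. Then for some $P^k\,\|\,m$, the exponent of the unit group modulo $P^k$ does not divide $p-1$. A group is not a union of two proper subgroups, so some primitive character modulo $P^k$ has order not dividing $p-1$. Hence the same is true of some primitive $\chi$ modulo $m$. Since $M\ge3$, the polynomial $L^*(u,\chi)$ is nonconstant.

The prime $p$ does not split completely in $\mathbb Q(\chi)$. Choose $\sigma\ne1$ in its decomposition group. The number $\Delta(\chi)$ divides a power of $p$, and $\sigma$ fixes every prime above $p$. So $\Delta(\chi^\sigma)/\Delta(\chi)$ is a unit whose conjugates all have absolute value $1$, and hence a root of unity. As $\chi$ is not real and $\chi^\sigma\neq\chi$, this relation violates LI. ∎

From now on $m$ is irreducible. Put
$$F=\mathbb F_q[T]/(m),\qquad G=F^\times,\qquad Q=q^M,\qquad N=Q-1.$$
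We identify $F$ with the polynomials of degree less than $M$. Let $V_n$ be the space of polynomials of degree less than $n$. Let $\mathcal M_n$ and $\mathcal P_n$ be the sets of monic and of monic irreducible polynomials of degree $n$.

We argue along sequences with $M\to\infty$, in which $q$ may vary. We write $X\lesssim Y$ for $X\le Q^{o(1)}Y$, with $o(1)$ uniform in all auxiliary variables. Thus $q$, $M$, the number of divisors of an integer of size $Q^{O(1)}$, and the number of divisors of a nonzero polynomial of degree at most $M$ are all $\lesssim1$. The letter $\delta$ denotes a fixed positive constant.

Fix a nontrivial additive character $\psi_0$ of $\mathbb F_q$. For $\xi\in\mathbb F_q((1/T))$, let $e(\xi)$ be $\psi_0$ of the coefficient of $T^{-1}$. Put $\psi(x)=e(x/m)$ for $x\in F$. Then $\psi(xy)=1$ for all $x\in V_n$ if and only if $y\in V_{M-n}$.

For $\chi\neq1$ we have $L(u,\chi)=\sum_{n<M}c_n(\chi)u^n$, where $c_n(\chi)=\sum_{f\in\mathcal M_n}\chi(f)$. If $\chi$ is nontrivial on $\mathbb F_q^\times$ ("odd"), then $L=L^*$. Otherwise ("even"), $L=(1-u)L^*$. In both cases $\deg L=M-1$.

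Let $\mathfrak g(\chi)=\sum_{x\in G}\chi(x)\psi(x)$ and $\mathfrak g_0(\chi)=\sum_{x\in\mathbb F_q^\times}\chi(x)\psi_0(x)$. Sort $x$ by degree and leading coefficient, and use $L(1,\chi)=0$ for even $\chi$. This gives
$$\mathfrak g(\chi)=\pm\Delta(\chi)\mathfrak g_0(\chi)\quad(\chi\text{ odd}),\qquad \mathfrak g(\chi)=\pm q\,\Delta(\chi)\quad(\chi\text{ even}).\tag{1}$$

On $|u|=q^{-1/2-\delta}$, Weil's theorem gives
$$\log|L(u,\chi)|\le\sum_{n\ge1} q^{-\delta n}\min(q^{n/2},M)\ll_\delta M^{1-\delta}.$$
By Cauchy's estimate,
$$|c_n(\chi)|\lesssim q^{n/2}.\tag{2}$$

**Lemma 1.** *Let $\rho\in G$ and $0\le a,b\le M$, and put $\mathcal L=\{(x,y)\in V_a\times V_b:y=\rho x\text{ in }F\}$. If $|\mathcal L|>\max(1,q^{a+b-M})$, then $\mathcal L$ consists of polynomial multiples of a single pair $(x_0,y_0)$, and $|\mathcal L|=q^{\min(a-\deg x_0,\ b-\deg y_0)}$.*

*Proof.* The lattice $\{(x,y)\in\mathbb F_q[T]^2:y\equiv\rho x\}$ has determinant $m$. Take a reduced basis for the degree function $\max(\deg x-a,\deg y-b)$. Its degrees $e_1\le e_2$ satisfy $e_1+e_2=M-a-b$, and $|\mathcal L|=q^{\max(0,-e_1)+\max(0,-e_2)}$. The hypothesis forces $e_1<0<e_2$. ∎

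## 3. Cyclotomic integers as sparse functions

In §§3–5 we consider a sequence of data $(q,m,\chi,\nu)$ with
$$M\to\infty,\qquad \operatorname{ord}\chi\gtrsim Q,\qquad \operatorname{ord}\chi\mid\nu,\qquad \nu\lesssim Q.$$
Put $s=\nu/\operatorname{ord}\chi\lesssim1$. Embed $G$ with index $s$ in a cyclic group $\Gamma$. Extend $\chi$ to a surjection $\Gamma\to\mu_\nu$ with the same kernel. This kernel has size $\lesssim1$. Convolutions are taken on $\Gamma$.

For each prime $\ell\mid\nu$, choose $g_\ell\in\Gamma$ with $\chi(g_\ell)$ of order $\ell$. Set
$$E=\Big(\sum_{z\in\ker\chi}z\Big)\prod_{\ell\mid\nu}(1-g_\ell)\in\mathbb Z[\Gamma],\qquad\varepsilon=\chi(E)\neq0.$$
Every character of $\Gamma$ kills $E$, except the $\chi^t$ with $(t,\nu)=1$. These send $E$ to $\sigma_t\varepsilon$, where $\sigma_t(\zeta_\nu)=\zeta_\nu^t$. Write $\|\alpha\|$ for the largest absolute value of a conjugate of $\alpha$. Then $\|\varepsilon\|\lesssim1$.

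For $\alpha\in\mathbb Z[\zeta_\nu]$, choose $\tilde\alpha\in\mathbb Z[\Gamma]$ with $\chi(\tilde\alpha)=\alpha$, and put $[\alpha]=E*\tilde\alpha$. This is an integer-valued function on $\Gamma$. It depends only on $\alpha$, because
$$[\alpha](z)=\frac1{|\Gamma|}\sum_{t\in(\mathbb Z/\nu)^\times}\sigma_t(\varepsilon\alpha)\,\bar\chi^t(z).\tag{3}$$
We have $[\alpha]*[\alpha']=[\varepsilon\alpha\alpha']$ and $[\alpha c_n(\chi)]=[\alpha]*1_{\mathcal M_n}$. By integrality and Parseval's identity,
$$|\operatorname{supp}[\alpha]|\le\|[\alpha]\|_2^2\lesssim\|\alpha\|^2.\tag{4}$$

The next lemma shows that a convolution of two large sparse functions is nonzero at few primes.

**Lemma 2.** *Let $n<M$ and $t_n=\max(1,q^{2n+2-M})$.*

(a) *If $\rho\in\Gamma\setminus\{1\}$, then at most $t_n$ primes $P\in\mathcal P_n$ make $\rho P$ a monic polynomial of degree at most $n$.*

(b) *If $X,Y$ have supports of sizes $A,B$, and $h\in\Gamma$, then $X*Y$ is nonzero at no more than $B+A\sqrt{Bt_n}$ points of $h\mathcal P_n$.*

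(c) *Let $\delta M\le n\le M/3$. Let $\alpha\ne0$ with $\|\alpha\|\lesssim1$. Let $\mathcal S\supseteq\mathcal P_n$ be a set of monic polynomials of degree at most $n$. Then $[\alpha]*1_{\mathcal S}$ is nonzero at $\gtrsim q^n$ points of some $h\mathcal P_n$.*

*Proof.* (a) We may assume $\rho\in G$. Apply Lemma 1 with $a=b=n+1$. If $|\mathcal L|>t_n$, each pair $(P,\rho P)$ is a multiple of $(x_0,y_0)$. If $x_0$ were constant, $P$ would divide the monic polynomial $\rho P$, forcing $\rho=1$. So $x_0$ determines $P$.

(b) Join $x\in\operatorname{supp}X$ to $y\in\operatorname{supp}Y$ when $xy\in h\mathcal P_n$. By (a), two distinct $x$ have at most $t_n$ common neighbours. So the degrees satisfy $\sum_y d_y(d_y-1)\le A^2t_n$. Cauchy–Schwarz now bounds the number of edges. This is the Kővári–Sós–Turán argument.

(c) Choose $h$ with $[\alpha](h)\neq0$. By (a) and (4), the convolution takes the value $[\alpha](h)$ at $hP$ for all but $\lesssim1$ primes $P\in\mathcal P_n$. ∎

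Call $a:\Gamma\to\mathbb Z$ **structured of level $J$** if $\|a\|_2^2\lesssim q^J$ and, for each $z\in\Gamma$,
$$a(zx)=\sum_{y\in F}c_y\psi(xy)\quad(x\in F),\qquad\sum_y|c_y|\lesssim1.$$
Here $a(z\cdot0)$ means $0$. In particular $|a|\lesssim1$.

**Lemma 3.** *Let $\alpha\in\mathbb Z[\zeta_\nu]$ satisfy $\|\alpha\|\lesssim q^{J/2}$. Suppose $\alpha$ is a linear combination, with algebraic integer coefficients, of products of $J$-element submultisets of the inverse zeros of $L(u,\chi)$. Then $[\alpha]$ is structured of level $J$.*

*Proof.* All but at most one inverse zero satisfy $\gamma\bar\gamma=q$. Hence $q^{J-1}$ divides $\alpha\overline{\Delta(\chi)}$. Put $\hat a(y)=\sum_{x\in G}[\alpha](zx)\psi(-xy)\in\mathbb Z[\zeta_p]$. By (3), $\hat a(0)=0$, and for $y\ne0$,
$$sN\,\hat a(y)=\sum_t\sigma_t\big(\varepsilon\alpha\chi(y/z)\big)\,\overline{\mathfrak g(\chi^t)}.$$
By (1), the right side is divisible by $q^{J-1}$. Since $p\nmid N$, so is $s\hat a(y)$.

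The conjugates of $\hat a(y)$ are the numbers $\hat a(cy)$ with $c\in\mathbb F_p^\times$. So if $\hat a(y)\neq0$, one of them has absolute value at least $q^{J-1}/s$. By (4), $\sum_y|\hat a(y)|^2\lesssim Qq^J$. Hence $|\operatorname{supp}\hat a|\lesssim Qq^{-J}$, and Cauchy–Schwarz gives $Q^{-1}\sum_y|\hat a(y)|\lesssim1$. ∎

For the rest of this section, $a$ is structured of level $J\le(1-\delta)M$. Call $h\in\Gamma$ **$n$-rich** if $a(hf)\ne0$ for $\gtrsim q^n$ elements $f\in V_n$.

**Lemma 4.** *If there is an $n$-rich point, with $\delta M\le n<M$, then $a$ is nonzero at $\gtrsim q^n$ points of some $h'\mathcal P_{n'}$ with $n'=n-o(M)$.*

*Proof.* Let $h$ be $n$-rich and put $\phi(x)=a(hx)^2=\sum_y c_y\psi(xy)$. There is $K\lesssim1$ such that $\sum|c_y|\le K$ and the mean of $\phi$ on $V_n$ is at least $1/K$.

Choose $P\in\mathcal P_{n-k}$ and $g\in V_k$ uniformly, where $k<n/2$. If $y\in V_{M-n}$, then $\psi(yPg)=1$. For other $y$, the mean of $\psi(yPg)$ is the probability that $yP\in V_{M-k}$. Apply Lemma 1 to the pairs $(P,yP)\in V_{n-k+1}\times V_{M-k}$. Either there are at most $q^{n-2k+1}$ such pairs, or they are all multiples of one pair $(x_0,y_0)$. In the second case there is at most one $P$, since a constant $x_0$ would force $y\in V_{M-n}$.

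So the probability is $O(Mq^{1-k})$, and $\mathbb E\,\phi(Pg)\ge1/K-O(KMq^{1-k})$. For a suitable $k=o(M)$ this is at least $1/(2K)$. Since $\phi\le K$ and $\phi(0)=0$, some $h'=hg$ with $g\neq0$ has the required property. ∎

Fix $z\in\Gamma$. Define a measure $w$ on $G$ and sets $U_n(x)$, for $x\in F$, by
$$w(y)=\Big|\frac1Q\sum_{x\in G}a(zx)^2\psi(-xy)\Big|,\qquad U_n(x)=\{y\in G:xy\in V_{M-n}\}.$$
Then $w(G)\lesssim1$ and $w(y)\lesssim q^{J-M}$. Average the Fourier expansion of $a(z\,\cdot)^2$ over $xV_n$. The term $y=0$ is negligible, so
$$zx\text{ is }n\text{-rich}\ \Longrightarrow\ w(U_n(x))\gtrsim1.\tag{5}$$

We will use two further facts. The first is Cauchy–Schwarz.

**(CS)** If sets $U^{(i)}$, $i\in I$, each have measure $\gtrsim1$, then $\gtrsim|I|^2$ ordered pairs have an intersection of measure $\gtrsim1$. Also, there is $\kappa\gtrsim1$ such that any subfamily whose pairwise intersections have measure less than $\kappa$ has $\lesssim1$ members.

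**(R)** Let $x,x'\in G$ and $k+n\ge J+\delta M$, and suppose $w(U_k(x)\cap U_n(x'))\gtrsim1$. Then $x'/x=f/b$, where $\deg b\le J-k+o(M)$ and $\deg f\le J-n+o(M)$. Moreover $b$ divides the polynomial $xy$ for every $y$ in the intersection.

To prove (R), note that the intersection has $\gtrsim q^{M-J}$ elements, and apply Lemma 1 to the pairs $(xy,x'y)\in V_{M-k}\times V_{M-n}$.

**Lemma 5.** *Suppose that $\delta M\le n\le J-\delta M$ and that there are $\gtrsim q^{J-n}$ points that are $n$-rich. Then there is a $J'$-rich point with $J'=J+o(M)$.*

*Proof.* Choose $z$, and $X\subset G$ with $|X|\gtrsim q^{J-n}$, so that all points of $zX$ are $n$-rich. Remove from $w$ the points that lie in $U_n(x)$ for fewer than $\kappa|X|$ elements $x\in X$. If $\kappa\gtrsim1$ is small enough, then by (5) we still have $w(U_n(x))\gtrsim1$ for $\gtrsim|X|$ elements $x\in X$. Both (CS) and (R) remain valid for the new measure.

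*An upper bound.* For $\delta M/2\le d\le J$ we claim that
$$\#\{x\in F:w(U_d(x))\gtrsim1\}\lesssim q^{J-d}.\tag{6}$$
Indeed, the function $x\mapsto\sum_yw(y)1_{V_{M-d}}(xy)$ on $G$ has mean $\lesssim q^{-d}$. By Parseval on $G$ and (2), the sum of its squared deviations from the mean is $\lesssim q^{M-d}\sum_y w(y)^2\lesssim q^{J-d}$. This proves (6).

*Lengthening.* Let $H(k)$ be the statement that $w(U_k(x))\gtrsim1$ for $\gtrsim q^{J-k}$ elements $x\in F$. We know $H(n)$. We show that, for $k\ge n$, $H(k)$ implies $H(k')$ uniformly for $k\le k'\le\min(3k/2,J)$.

Put $d=2k-k'$. Then
$$U_k(x)\cap U_k(x')\subset U_d(T^{k-d}x+x').$$
By (CS) and (6), there are $\gtrsim q^{2J-2k}/q^{J-d}=q^{J-k'}$ pairs $(x,x')$ that share one value of $T^{k-d}x+x'$ and satisfy $w(U_k(x)\cap U_k(x'))\gtrsim1$. Apply (CS) to these intersections. We get a pair $(x_0,x_0')$ whose intersection meets those of $\gtrsim q^{J-k'}$ of the pairs $(x,x')$ in measure $\gtrsim1$.

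The differences $v=x-x_0$ are distinct, and $T^{k-d}v=x_0'-x'$. If $y$ lies in all four sets, then both $vy$ and $T^{k-d}vy$ lie in $V_{M-k}$. Multiplying $vy$ by $T^{k-d}$ involves no reduction modulo $m$, so $vy\in V_{M-k'}$. This proves $H(k')$.

*Conclusion.* After boundedly many steps we obtain $v\ne0$ and $k=J-o(M)$ with $w(U_k(v))\gtrsim1$. Because of the points removed from $w$, we have $w(U_k(v)\cap U_n(x))\gtrsim1$ for $\gtrsim|X|$ elements $x\in X$. By (R), each of these is $vf/b$ with $\deg b=o(M)$ and $\deg f\le J-n+o(M)$. One denominator $b$ serves for $\gtrsim|X|$ of them.

Since the points $zx$ are $n$-rich, $a(zvb^{-1}fg)\ne0$ for $\gtrsim q^J$ pairs $(f,g)$ with $g\in V_n$. By the divisor bound, these give $\gtrsim q^J$ distinct products $fg\in V_{J+o(M)}$. ∎

## 4. There are no two large factors

**Proposition 6.** *If $q\to\infty$, there is no factorization $L(u,\chi)=L_1L_2$ over $\mathbb Q(\zeta_\nu)$ with both degrees at least $\delta M$.*

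*Proof.* Write $L_1=\sum A_iu^i$ and $L_2=\sum B_iu^i$, with $A_0=B_0=1$. The coefficients lie in $\mathbb Z[\zeta_\nu]$, and
$$\|A_i\|,\ \|B_i\|\le2^Mq^{i/2}\lesssim q^{i/2}.$$
This is the only place where we need $q$ to be large.

Let $n=\lfloor\delta M/10\rfloor$. We have
$$[\varepsilon^3]*1_{\mathcal M_n}=\sum_{i+j=n}[\varepsilon^3A_iB_j].$$
By Lemma 2(c), some term is nonzero at $\gtrsim q^n$ points of a translate of $\mathcal P_n$. Exchanging $L_1$ and $L_2$ if necessary, assume $i\le j$, and write this term as $[A_i]*[\varepsilon^2B_j]$. Lemma 2(b) gives $q^n\lesssim q^j+q^{i+j/2}$, so $i=o(M)$. Thus $[A_i]$ has support of size $\lesssim1$. Hence $[\varepsilon^2B_j]$ is nonzero at $\gtrsim q^n$ points of some $h\mathcal P_n$.

Let $D=\deg L_1$ and $\beta=A_D$, so that $\beta\bar\beta$ is $q^D$ or $q^{D-1}$. By Lemma 3, the function
$$a=[\beta]*[B_j]=[\varepsilon\beta B_j]$$
is structured of level $J=D+j$. Also $[\bar\beta]*a=\beta\bar\beta\,[\varepsilon^2B_j]$. Summing absolute values over $h\mathcal P_n$ gives
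$$q^{D+n}\lesssim\sum_z\big|[\bar\beta](z)\big|\sum_{P\in\mathcal P_n}|a(hz^{-1}P)|.$$
Each inner sum is $\lesssim q^n$. The support size and the squared norm of $[\bar\beta]$ are both $\lesssim q^D$. By Cauchy–Schwarz, $\gtrsim q^D$ of the inner sums are $\gtrsim q^n$. So there are $\gtrsim q^D$ points that are $(n+1)$-rich.

By Lemmas 5 and 4, $a$ is nonzero at $\gtrsim q^{D+n}$ points of some $h'\mathcal P_{n'}$ with $n'=D+n+o(M)$. But $a=[B_j]*[\beta]$, so Lemma 2(b) gives
$$q^{D+n}\lesssim q^D+q^{n+D/2}\big(1+q^{D+n-M/2}\big).$$
This is false, because $n,D\gg M$ and $D+2n\le(1-4\delta/5)M$. ∎

## 5. There is no small factor

We need Hayes's estimate [H], a consequence of Weil's theorem. Every $\xi\in\mathbb F_q((1/T))$ can be written as $c/g+\theta$, with $g$ monic, $(c,g)=1$, $\deg g\le n/2$ and $|\theta|<|g|^{-1}q^{-n/2}$. For any such expression,
$$\mathbb E_{P\in\mathcal P_n}e(\xi P)=\frac{\mu(g)}{\varphi(g)}\,e(\theta T^n)\,1_{|\theta|<q^{-n}}+O(nq^{1-n/4}).\tag{7}$$

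**Proposition 7.** *With no assumption on $q$, the polynomial $L^*(u,\chi)$ has no factor over $\mathbb Q(\zeta_\nu)$ of degree $D$ with $1\le D=o(M)$.*

*Proof.* Let $L_1=\sum A_iu^i$ be such a factor, with $A_0=1$. Write $1/L_1=\sum H_ju^j$ and $L/L_1=\sum B_ju^j$. For $j<M$ we have $\|H_j\|\le\binom{j+D}{D}q^{j/2}\lesssim q^{j/2}$. By (2), it follows that $\|B_j\|\lesssim q^{j/2}$.

Put $\lambda_j=[\varepsilon H_j]$ and $b_j=[\varepsilon B_j]$, and let both be zero for $j<0$. With sums over monic polynomials, for $j<M$,
$$b_j(z)=\sum_f\lambda_{j-\deg f}(z/f),\qquad\lambda_j(z)=\sum_d\mu(d)\,b_{j-\deg d}(z/d).\tag{8}$$
Let $J=\lfloor M/3\rfloor$ and $j_0=\lfloor J/200\rfloor$. By Lemma 3, $a=b_J$ is structured of level $J$. We will show that $\|\lambda_j\|_1\lesssim1$ for $j\le j_0$, and that this is too small.

**Step 1.** *For $z\in\Gamma$ and $-3j_0\le j\le j_0$, we have $a(zP)=b_j(z)$ for all but $\lesssim q^{7J/8}$ primes $P\in\mathcal P_{J-j}$.*

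In the sum $a(zP)=\sum_f\lambda_{J-\deg f}(zP/f)$, the terms with $P\mid f$ add up to $b_j(z)$. We count the $P$ for which some term with $P\nmid f$ is nonzero.

First let $\deg f\ge J/8$. The elements $P/f\in G$ with $P\nmid f$ are distinct, by unique factorization, because $2J+3j_0<M$. So by (4) these terms affect $\lesssim q^{7J/8}$ primes.

Now let $\deg f<J/8$. Put $k=J-\deg f$ and $k_1=\lfloor k/2\rfloor$. Expand $1/L_1$ as a sum over compositions, and single out the part that covers the step from $k_1$ to $k_1+1$. This gives
$$H_k=-\sum_{0\le l<i\le D}H_{k_1-l}\cdot A_iH_{k-k_1+l-i}.$$
So $\lambda_k$ is a sum of $\lesssim1$ convolutions of two functions with supports of size $\lesssim q^{J/2}$. By Lemma 2(b), each $f$ affects $\lesssim q^{3J/4}$ primes. Summing over $f$ completes Step 1.

**Step 2.** *For $h\in\Gamma$ and $0\le j\le j_0$, put*
$$\Theta_{h,j}(f)=\sum_{d\mid f}\mu(f/d)\,b_{j-\deg(f/d)}(hd).$$
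*Then $\sum|\Theta_{h,j}(f)|\lesssim1$, where the sum is over monic $f$ of degree at most $3j_0$.*

Put $J'=J-j+\deg f$, and expand $a(hx)=\sum_yc_ye(xy/m)$. By Step 1 and the bound $|a|\lesssim1$, up to an error $\lesssim q^{-J/10}$ we have
$$\Theta_{h,j}(f)=\sum_yc_y\sum_{d\mid f}\mu(f/d)\,\mathbb E_{P\in\mathcal P_{J'-\deg d}}\,e(ydP/m).$$
The degrees of these primes lie between $J-j_0$ and $J+3j_0$.

Call $y$ *major* if $y/m=c/g+\theta$ with $(c,g)=1$, $\deg g\le J/4$ and $|\theta|<q^{j_0-J}$. If $y$ is not major, any nonzero main term in (7) for $\xi=yd/m$ has a denominator of degree greater than $J/4-3j_0$. So in this case the average over $P$ is $\lesssim q^{-J/10}$.

If $y$ is major, then (7) shows that, up to the same error, the average equals
$$\frac{\mu(g/(g,d))}{\varphi(g/(g,d))}\;e(\theta T^{J'})\,1_{|\theta|<q^{-J'}}.$$
This depends on $d$ only through $(g,d)$. Hence its sum against $\mu(f/d)$ vanishes unless $f\mid g$. By the divisor bound, each major $y$ contributes $\lesssim|c_y|$ to $\sum_f|\Theta_{h,j}(f)|$. The errors total $\lesssim q^{3j_0-J/10}\le1$. This completes Step 2.

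**Step 3.** *There is a set $\mathcal H\subset\Gamma$ of size $\lesssim1$ such that each $b_j$ with $j\le j_0$ is supported on the points $hf$, where $h\in\mathcal H$ and $f$ is monic of degree at most $2j_0$.*

It suffices to treat one coset $zG$. Put $n=J-j_0$. Let $X$ be the set of $x\in G$ such that $b_j(zx)\neq0$ for some $j\le j_0$. By Step 1 and (5), $w(U_n(x))\gtrsim1$ for all $x\in X$.

Take a maximal subfamily as in the second part of (CS). This gives $X_0\subset X$ of size $\lesssim1$ such that each $x\in X$ has $w(U_n(x_0)\cap U_n(x))\gtrsim1$ for some $x_0\in X_0$. By (R), $x=x_0f/b$ with $\deg f\le 2j_0$, and $b$ divides $x_0y$ for a set of $y$ of measure $\gtrsim1$. Each polynomial $x_0y$ has $\lesssim1$ divisors, so only $\lesssim1$ values of $b$ occur. Normalize $f$ to be monic and take the points $zx_0/b$. This completes Step 3.

**Step 4.** Let $0\le j\le j_0$. By (8) and Step 3, $\lambda_j$ is supported on points $hf$ with $h\in\mathcal H$ and $f$ monic of degree at most $3j_0$. In (8), write each squarefree $d$ as $d_1d_2$, with $d_1\mid f$ and $(d_2,f)=1$. Then
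$$\lambda_j(hf)=\sum_{(d_2,f)=1,\ \deg d_2\le j}\mu(d_2)\,\Theta_{h/d_2,\,j-\deg d_2}(f).$$

If a term is nonzero, then $hf/(d_1d_2)=h'f'$ for some $d_1\mid f$ and some $h',f'$ as in Step 3. That is, $h/h'=f'd_2/(f/d_1)$. An element of $G$ is represented by at most one rational function whose numerator and denominator have degree less than $M/2$. As $(d_2,f)=1$, the polynomial $d_2$ divides the numerator of the function representing $h/h'$. So only $\lesssim1$ values of $d_2$ occur, and Step 2 gives $\|\lambda_j\|_1\lesssim1$.

Since $\varepsilon$ is a nonzero algebraic integer, we can choose $t$ with $|\sigma_t\varepsilon|\ge1$. Applying $\chi^t$ to $\lambda_j$ gives $|\sigma_tH_j|\lesssim1$ for $j\le j_0$. Apply $\sigma_t$ to the identity
$$L_1(u)\sum_{j\le j_0}H_ju^j=1+\sum_{i\le D,\ j\le j_0<i+j}A_iH_ju^{i+j},$$
and evaluate at a zero of $\sigma_tL_1$. This zero has absolute value $q^{-1/2}$, and $\|A_i\|\le2^Dq^{i/2}$. We get $1\lesssim q^{-j_0/2}$, a contradiction. ∎

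*Proof of Theorem B.* If part 1 failed for every choice of constants, we would obtain a sequence contradicting Proposition 7.

If the irreducibility in part 2 failed, we would obtain a sequence with $q\to\infty$ and nontrivial factorizations $L^*=L_1L_2$. Pass to a subsequence on which the smaller degree divided by $M$ converges. A zero limit contradicts Proposition 7. A positive limit contradicts Proposition 6, after attaching the factor $1-u$, if present, to $L_2$.

Finally, suppose that along a sequence with $q\to\infty$ some quotient $\gamma/\gamma'=\zeta\neq1$ is a root of unity. Let $\nu$ be the least common multiple of the orders of $\zeta$ and $\chi$. Since $[\mathbb Q(\zeta_\nu):\mathbb Q(\chi)]\le M^2$, we have $\nu\lesssim Q$. The polynomials $L^*(u)$ and $L^*(\zeta u)$ are then irreducible over $\mathbb Q(\zeta_\nu)$ and share a root, so they are equal. Hence one of any two consecutive coefficients vanishes. But the coefficient of $u^n$ is $c_n(\chi)$ or $\sum_{i\le n}c_i(\chi)$. By Lemma 2(c), it is nonzero for $M/4\le n\le M/3$. ∎

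## 6. Proof of Theorem A

Fix $q\ge q_0$ and $r$, and let $M\to\infty$. We may assume $\eta\le1/4$.

### 6.1 The Frobenius group

Index coordinates by the inverse zeros $\gamma$ of all the $L^*(u,\chi)$. Let $\Omega$ be the closure of the group generated by $\Phi=(\gamma/\sqrt q)_\gamma$, with its Haar probability measure. For $\omega\in\Omega$ put
$$T_\chi(\omega)=\sum_{\gamma\text{ of }\chi}\frac{\gamma}{\gamma-1}\,\omega_\gamma,\qquad Z_a(\omega)=-\sum_{\chi\ne1}\bar\chi(a)T_\chi(\omega).$$
Then $|T_\chi|\le4M$ and $T_{\bar\chi}=\overline{T_\chi}$. The explicit formula [Ca, Theorem 2.5] shows that for large $X$,
$$\Big|NXq^{-X/2}\big(\Pi(X;a)-\Pi(X;b)\big)-\big(Z_a(\Phi^X)-Z_b(\Phi^X)\big)\Big|<5.$$
The bounded discrepancy comes from squares of primes. Each class has at most two square roots, so this holds in every characteristic.

The powers $\Phi^X$ equidistribute in $\Omega$. So the lower density of the ordering given by $\mathbf a=(a_1,\dots,a_r)$ is at least the measure of the open set
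$$O_{\mathbf a}=\{\omega:Z_{a_i}(\omega)-Z_{a_{i+1}}(\omega)>5\text{ for all }i<r\}.$$
It suffices to prove that, for some $c>0$ and all but $O(N^{r-c})$ tuples,
$$\operatorname{meas}O_{\mathbf a}\ge\frac1{r!}-O\Big(\frac{\log M}M\Big).\tag{9}$$
Indeed, we may apply (9) to all permutations of a tuple. Since the orderings are disjoint, the upper bounds follow.

### 6.2 Stickelberger vectors

Fix a valuation $v$ of $\overline{\mathbb Q}$ with $v(q)=1$, and write $Q=p^{n_0}$. Let $\chi_1$ be the inverse of the Teichmüller character of $G$, and put $\chi_k=\chi_1^k$. Stickelberger's theorem [W, §6.2] says that for $k\not\equiv0\pmod N$,
$$v(\mathfrak g(\chi_k))-\frac M2=\frac M{n_0}S(k),\qquad S(k)=\sum_{0\le l<n_0}\Big(\!\Big(\frac{p^lk}N\Big)\!\Big).\tag{10}$$
Here $((x))=\{x\}-\frac12$ for $x\notin\mathbb Z$, and $((x))=0$ for $x\in\mathbb Z$.

Let $\mathcal E$ be the Euclidean space of real functions of $t\in(\mathbb Z/N)^\times$, with inner product given by averaging. Let $\mathsf P$ be the orthogonal projection whose kernel consists of the functions of $t\bmod(q-1)$. Put
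$$S_k(t)=S(kt),\qquad u_k=\frac{M-1}{\deg L^*(u,\chi_k)}\,\mathsf PS_k.$$
The scalar factor is $1+O(1/M)$, and $u_{-k}=-u_k$.

**Lemma 8.** (a) *For all $W\in\mathcal E$, $\sum_k\langle u_k,W\rangle^2\lesssim\|W\|^2$.*

(b) *For each $j\not\equiv0\pmod N$, all but $\lesssim N^{3/4}$ values of $k$ satisfy $\|u_k\|\ge1/10$ and $\|u_k-u_{k+j}\|\ge1/20$.*

*Proof.* Write $e_N(x)=e^{2\pi ix/N}$. We have
$$((x/N))=\sum_{h\not\equiv0}\alpha_he_N(hx),\qquad\alpha_h=\frac i{2N}\cot\frac{\pi h}N,$$
and $|\alpha_h|\le1/|h|$ for $|h|\le N/2$. So $S(x)=\sum_h\beta_he_N(hx)$, where $\beta_h=\sum_l\alpha_{hp^{-l}}$.

(a) By Parseval,
$$\sum_k|\mathbb E_tW(t)e_N(hkt)|^2\le\gcd(h,N)\frac N{\varphi(N)}\|W\|^2.$$
Also $\sum_h|\beta_h|\gcd(h,N)^{1/2}\lesssim1$. The triangle inequality gives (a) for the $S_k$, and hence for the $u_k$. Since $\dim\ker\mathsf P\le q$, it also gives $\sum_k\|S_k-\mathsf PS_k\|^2\lesssim1$.

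(b) Let $\rho(x)=\mathbb E_te_N(xt)$. If $x$ has additive order $o$, then $\rho(x)=\mu(o)/\varphi(o)$. Hence $\sum_x|\rho(x)|\lesssim1$, and $\rho(j)\le1/2$ for $j\not\equiv0$. For any $j$,
$$\mathbb E_tS_{k+j}(t)e_N(-kt)=\beta_1\rho(j)+\sum_{h\not\equiv1}\beta_h\,\rho\big((h-1)k+hj\big).\tag{11}$$
The mean over $k$ of the absolute value of the last sum is
$$\lesssim\frac1N\sum_{l<n_0}\ \sum_{0<|h|\le N/2,\ hp^l\not\equiv1}\frac{\gcd(hp^l-1,N)}{|h|}\lesssim N^{-1/4}.$$
To see this, first let $|h|\le N^{1/4}$. The gcd divides both of the nonzero integers $hp^l-1$ and $h-p^{n_0-l}$, and one of them is $O(N^{3/4})$. For larger $|h|$, use $\sum_{x\bmod N}\gcd(x,N)\lesssim N$.

Next, $\beta_1=\frac i{2N}\sum_l\cot(\pi p^l/N)$. All these cotangents are positive, apart from one negligible term when $p=2$. So $0.15\le|\beta_1|\le1$ for large $N$.

Therefore, outside $\lesssim N^{3/4}$ values of $k$, the averages of $u_k$ and $u_{k+j}$ against $e_N(-kt)$ are within $1/100$ of $\beta_1$ and $\beta_1\rho(j)$ respectively. Both inequalities follow. ∎

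Call $\chi=\chi_k$ **good** if its order is at least $Q^{1-\eta}$ and $\|u_k\|\ge1/10$. The good characters are closed under conjugation, and only $\lesssim N^{1-\eta}$ characters are not good. For good $\chi=\chi_k$ put $v_\chi=20(\log N)u_k$.

**Lemma 9.** *There is a continuous map $W\mapsto\omega_W$ from $\mathcal E$ to $\Omega$ such that, for all good $\chi$ and all $\omega\in\Omega$,*
$$T_\chi(\omega\omega_W)=e^{i\langle W,v_\chi\rangle}T_\chi(\omega).$$

*Proof.* The group $\Omega$ is the annihilator of the lattice of integer vectors $(n_\gamma)$ with $\prod(\gamma/\sqrt q)^{n_\gamma}=1$. So $(e^{ix_\gamma})_\gamma\in\Omega$ for every real vector $x$ orthogonal to this lattice. For each $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, the vector $(v(\sigma\gamma)-\frac12)_\gamma$ is orthogonal to it.

Let $x^{(t)}$ be the average of these vectors over all $\sigma$ with $\sigma\zeta_N=\zeta_N^t$. Suppose $\gamma$ belongs to a good character $\chi_k$, and let $D=\deg L^*(u,\chi_k)$. By Theorem B with $\nu=N$, $\sigma\gamma$ is uniformly distributed over the inverse zeros of $L^*(u,\chi_{kt})$. Hence
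$$x^{(t)}_\gamma=\frac{v(\Delta(\chi_{kt}))-D/2}D.$$
By (1) and (10), this equals $MS_k(t)/(n_0D)$ plus a function of $t\bmod(q-1)$. So we may take $\omega_W=(e^{ix_\gamma})_\gamma$, where
$$x=20(\log N)\,\frac{n_0(M-1)}M\;\mathbb E_t\,(\mathsf PW)(t)\,x^{(t)}.\qquad∎$$

### 6.3 The variance is rarely small

Put $\Sigma(\omega)=\sum_{\chi\text{ good}}|T_\chi(\omega)|^2$.

**Lemma 10.** *The set where $\Sigma(\omega)<N^{1-\eta/4}$ has measure $O(\log M/M)$.*

*Proof.* Let $\chi$ be good. By Theorem B, its inverse zeros are distinct and no quotient of two of them is a root of unity. So the corresponding characters $\omega\mapsto\omega_\gamma$ remain distinct on the identity component of $\Omega$.

On each component, $T_\chi$ is therefore a Laurent polynomial whose nonzero coefficients have absolute value at least $1/2$. By repeated use of Jensen's formula, its Mahler measure is at least the absolute value of its lexicographically leading coefficient. Hence $\int\log|T_\chi|\ge-\log2$.

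Let $N'\ge N/2$ be the number of good characters. The function $\log(16M^2N'/\Sigma)$ is nonnegative. By concavity of the logarithm, its integral is at most $\log(64M^2)$. On the set in question it exceeds $(\eta/4)\log N$. Now apply Markov's inequality. ∎

### 6.4 Normal approximation

Fix $\omega$ with $\Sigma=\Sigma(\omega)\ge N^{1-\eta/4}$, so that $\Sigma\ge N^{15/16}$. Let $W$ be a standard Gaussian vector in $\mathcal E$. The good characters contribute to $Z_a(\omega\omega_W)$ the real random variable
$$Y_a=-\sum_{\chi\text{ good}}\bar\chi(a)T_\chi(\omega)e^{i\langle W,v_\chi\rangle}.$$
Since $\|v_\chi\|\ge2\log N$, its mean is $O(N^{-10})$. Moreover,
$$\mathbb E_WY_aY_b=\sum_{\chi,\chi'}\bar\chi(a)\chi'(b)\,T_\chi\overline{T_{\chi'}}\,e^{-\|v_\chi-v_{\chi'}\|^2/2}.$$

Call a pair of good characters *close* if $\|v_\chi-v_{\chi'}\|<\log N$. The other pairs contribute $O(N^{-10})$. A close pair has $\langle v_\chi,v_{\chi'}\rangle\ge\|v_\chi\|^2/2$. So by Lemma 8(a) there are $\lesssim N$ close pairs. By Lemma 8(b), only $\lesssim N^{3/4}$ of them have any given quotient $\chi'/\chi\neq1$. Orthogonality of characters now gives, for independent uniform $a,b\in G$,
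$$\mathbb E_{a,b}|\mathbb E_WY_aY_b|^2\lesssim N,\qquad\mathbb E_a|\mathbb E_WY_a^2-\Sigma|^2\lesssim N^{7/4}.$$
By Chebyshev's inequality, for all but a proportion $\lesssim N^{-1/16}$ of tuples, the vector $\mathbf Y=\Sigma^{-1/2}(Y_{a_1},\dots,Y_{a_r})$ has covariance matrix $I+O(N^{-1/32})$. Consider such a tuple.

We use Chatterjee's second order Poincaré inequality [Ch, Theorem 2.2]. Let $g$ be a $C^2$ function such that $g(W)$ has a finite fourth moment and variance $\sigma^2$. Then the total variation distance from $g(W)$ to the normal law with the same mean and variance is at most
$$2\sqrt5\,\sigma^{-2}\,(\mathbb E\|\nabla g\|^4)^{1/4}\,(\mathbb E\|\nabla^2g\|_{\rm op}^4)^{1/4}.$$

Take $g=\sum_i\theta_iY_{a_i}$, where $\theta$ is a unit vector. Lemma 8(a) and its dual form give $\|\nabla^2g\|_{\rm op}\lesssim1$ and $\|\nabla g\|^2\lesssim\Sigma$ everywhere. So the distance is $\lesssim\Sigma^{-1/2}$, uniformly in $\theta$. Hence the characteristic function of $\mathbf Y$ is within $O(N^{-1/32})$ of that of the standard Gaussian, uniformly on $\mathbb R^r$.

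Add to $\mathbf Y$ an independent Gaussian vector with covariance $\tau^2I$. By Fourier inversion, the density of the sum is everywhere within $O(N^{-1/32}\tau^{-r})$ of the density of $\mathcal N(0,(1+\tau^2)I)$. Integrate over the region where all $|x_i|\le1/\tau$ and all $x_i-x_{i+1}>2\tau^{1/2}$. Take $\tau=N^{-2c}$, where $0<c\le\eta/8$ is small in terms of $r$. We obtain
$$\mathbb P_W\big(Y_{a_i}-Y_{a_{i+1}}>N^{-c}\Sigma^{1/2}\text{ for all }i<r\big)\ge\frac1{r!}-O(N^{-c}).$$

It remains to account for the characters that are not good. For every $W$, orthogonality gives
$$\mathbb E_a|Z_a(\omega\omega_W)-Y_a|^2\lesssim N^{1-\eta}.$$
So this difference exceeds $\frac14N^{-c}\Sigma^{1/2}$ in absolute value with probability $\lesssim N^{-\eta/2}$ in $(a,W)$. Put $P(\omega,\mathbf a)=\mathbb P_W(\omega\omega_W\in O_{\mathbf a})$. Since $\frac12N^{-c}\Sigma^{1/2}>5$, we have shown that
$$\mathbb E_{\mathbf a}\max\Big(0,\frac1{r!}-P(\omega,\mathbf a)\Big)\ll N^{-c},\tag{12}$$
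uniformly for $\omega$ outside the set in Lemma 10.

By invariance of Haar measure, $\operatorname{meas}O_{\mathbf a}=\int P(\omega,\mathbf a)\,d\omega$. Integrate (12) over the complement of the set in Lemma 10, and apply Markov's inequality in $\mathbf a$. This gives (9) for all but $O(N^{r-c/2})$ tuples, and proves Theorem A. ∎

## 7. Proof of Corollary C

We find a prime at which exactly one inverse zero is a unit. The use of such a prime is familiar from Zarhin's work on abelian varieties of K3 type.

Here $q=p$. If a prime $\ell$ divides $N$ but not $p-1$, then $p$ has order $M$ modulo $\ell$, so $\ell>M$. There are thus at most $M\log p/\log M$ such primes. Each divides $p^a+p-1$ for at most one $a\in[1,M-1]$. So for large $M$, some $k=p^a+p-1$ with $a$ in this range is coprime to $N$.

The character $\chi_{-k}$ is then a Galois conjugate of $\chi$, and it suffices to treat it. The base-$p$ digit sum of $k$ is $p$, and $k\equiv1\pmod{p-1}$. By (1) and Stickelberger's theorem,
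$$v(\Delta(\chi_k))=\frac p{p-1}-\frac1{p-1}=1.$$
So the inverse zeros of $L(u,\chi_{-k})$ satisfy $\sum(1-v(\gamma))=1$, with $0\le v(\gamma)\le1$.

The coefficient $c_1(\chi_{-k})=-\sum\gamma$ reduces to $\sum_{c\in\mathbb F_p}(T+c)^k=T-T^{p^a}$, which is nonzero in $F$. Hence exactly one $\gamma$ has valuation $0$, and all the others have valuation $1$.

Suppose $\prod(\gamma/\sqrt q)^{n_\gamma}$ is a root of unity. By Theorem B, any inverse zero $\gamma_0$ can be moved to the one of valuation $0$ by an automorphism fixing $\mathbb Q(\chi)$. Taking valuations gives $n_{\gamma_0}=\frac12\sum_\gamma n_\gamma$ for every $\gamma_0$. Since $M-1>2$, all the $n_\gamma$ vanish. ∎
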